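# Finite-time loss of all Hölder regularity for the unforced incompressible porous media equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth solutions of the unforced IPM equation on $\mathbb R^d$ and $\mathbb T^d$, $d\ge2$, whose density and velocity leave every Hölder class $C^\beta$, $\beta>0$, at their first singular time. On $\mathbb R^d$ the density can be nonnegative and compactly supported. More generally, we prescribe the Hölder exponent, time and location of the singularity, with no symmetry assumption. We also show that arbitrarily small smooth perturbations of the unstable stratification $\rho=x_d$ can blow up in the same way.

## 1. Introduction

Let $\Omega=\mathbb R^d$ or $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, with $d\ge2$, and let $e=e_d$. The incompressible porous media (IPM) equation is
$$\partial_t\rho+u\cdot\nabla\rho=0,\qquad u=-\nabla\pi-\rho e,\qquad \operatorname{div}u=0. \tag{1}$$
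Thus $u=-\mathbb P(\rho e)$, where $\mathbb P$ is the Leray projection (the identity on constants when $\Omega=\mathbb T^d$). A *smooth solution* is one that is smooth in time with values in $H^\infty=\bigcap_kH^k(\Omega)$.

### Known results

Córdoba and Martínez-Zoroa [CM] proved blowup on $\mathbb R^2$ with a force in $L^\infty_tC^\infty_x$. Alpöge, Buckmaster and Coiculescu [ABC1] obtained a space-time smooth force on $\mathbb T^2$.

The best results without forcing are due to Dai [D] and Zheng [Z]. Each constructs an odd smooth datum on $\mathbb T^2$ for which $\partial_2\rho(t,0)$ and $\partial_1u_1(t,0)$ tend to $+\infty$ in finite time. These are losses of Lipschitz regularity. Zheng shows that his density converges in every $C^\beta$, $\beta<1$, at the singular time.

Small perturbations of the stable stratification $-x_2$ are global [E], even in $H^s(\mathbb R^2)$ for every $s>2$ [BCSW]. Kiselev and Yao [KY] proved unbounded Sobolev growth and instability results for stratified states, but these do not give finite-time blowup.

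### New results

**Theorem 1.** Let $\bar\rho$ be a smooth solution on $[0,T]$ with $\int_0^T\|\nabla\bar u\|_\infty\,dt\le1$. Let $x_*\in\Omega$, $\alpha\in[0,1]$, $\beta_0\in(0,1)$ and $\eta>0$. There is a smooth solution $\rho$ on $[0,T)$ with $\|\rho(0)-\bar\rho(0)\|_{C^{\beta_0}}<\eta$ and the following properties.

**(a)** $\rho$ and $u$ extend to bounded continuous functions on $[0,T]\times\Omega$. They stay bounded in $C^\beta$ for $0<\beta<\alpha$. Outside any neighbourhood of $x_*$, the density stays bounded in every $C^k$.

**(b)** For every $\beta\in(\alpha,1]$,
$$\limsup_{x\to x_*}\frac{|\rho(T,x)-\rho(T,x_*)|}{|x-x_*|^\beta}=\limsup_{x\to x_*}\frac{|u(T,x)-u(T,x_*)|}{|x-x_*|^\beta}=\infty .$$
Consequently the $\beta$-Hölder seminorms of $\rho(t)$ and $u(t)$ tend to infinity as $t\uparrow T$.

**(c)** Along a particle trajectory ending at $x_*$, both $\partial_d\rho$ and $\partial_1u_1$ tend to $+\infty$ as $t\uparrow T$.

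**(d)** If $\bar\rho(0)$ has compact support, so does $\rho(0)$. If $\bar\rho\ge0$ and $\bar\rho(T,x_*)>0$, then $\rho\ge0$. If $\bar\rho$ is odd and $x_*=0$, then $\rho$ is odd and the trajectory in (c) is the origin.

**Theorem 2.** For every $J\in\mathbb N$, $\eta>0$ and $\alpha\in[0,1]$ there is a datum with $\rho(0)-x_d\in H^\infty(\Omega)$ and $\|\rho(0)-x_d\|_{H^J}<\eta$ whose solution blows up at a finite time $T$. Properties (a)–(c) hold for $\rho-x_d$ and $u$.

Every smooth datum satisfies the hypothesis of Theorem 1 for all small $T$. So data that blow up at a prescribed point, as early as desired, are $C^{\beta_0}$-dense among smooth data. As for any smooth solution, $\|u(t)\|_2\le\|\rho(t)\|_2=\|\rho(0)\|_2$ in Theorem 1.

The odd case on $\mathbb T^2$ with $\alpha=1$ gives the theorems of Dai and Zheng. To my knowledge, the following are new:

- blowup of a Hölder norm of exponent less than one, and, for $\alpha=0$, of all Hölder norms at once;
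- unforced blowup from smooth finite-energy data on $\mathbb R^2$ and $\mathbb R^3$;
- the density statement and Theorem 2.

No stability of these singularities is claimed.

### Method and credit

The cascade of layers and its angular amplification mechanism come from [CM]. Using a sawtooth profile to keep a one-sided bound on the pressure Hessian comes from OpenAI's Euler construction [O], adapted to IPM in [D, Z]. Identity (3), the energy estimate in Lemma 4 and the computation in Lemma 5 are taken from [D, Z] and reproved here. We prescribe the singular state and solve backward, as in [CMZ], and let the expansion order increase slowly, as in [ABC2].

In [D, Z], the steep part of a wave of wavelength $\varepsilon$ occupies a fraction $\delta\gg\varepsilon$ of each period. Destroying Hölder regularity requires $\delta=\varepsilon^M$ with $M$ large, which those expansions do not allow. We expand the particle map instead of the density. Its equations contain at most one fast derivative in each product, so the coefficients are bounded uniformly in $\delta$ (Step 2 below). The other new ingredients are the Hessian bound in this regime (Steps 3 and 4) and a polynomial persistence estimate (Lemma 3), which replaces Gevrey estimates.

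Apart from standard local well-posedness, the proof is self-contained.

## 2. Solutions with semiconvex pressure

Equation (1) is invariant under $(\rho,u,\pi)\mapsto a\,(\rho,u,\pi)(t_0+at)$ for every real $a$. We therefore reverse time, and construct a solution on $[0,1]$ that is singular at $t=0$ and smooth for $t>0$.

To treat both theorems together, we allow a linear stratification:
$$\rho=-\lambda x_d+\rho^\circ,\qquad \pi=\tfrac12\lambda x_d^2+\pi^\circ,\qquad \lambda\ge0,\qquad\rho^\circ(t)\in H^\infty .$$
Then $u=-\mathbb P(\rho^\circ e)$, $\nabla\pi^\circ=-(1-\mathbb P)(\rho^\circ e)$ and $\rho^\circ_t+u\cdot\nabla\rho^\circ=\lambda u_d$. Functions on $\mathbb T^d$ are viewed as periodic functions on $\mathbb R^d$.

Fix $s=d+4$. By the standard energy method (cf. [CGO]), smooth data have a unique smooth solution, which continues as long as $\|\rho^\circ\|_{H^s}$ stays bounded.

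Let $X(t,y)$ be the flow of $u$, with $X(0)=\mathrm{id}$. Put
$$\rho_0=\rho(0),\qquad F=DX,\qquad g=\nabla\rho\circ X,\qquad H=\nabla^2\pi\circ X,\qquad S=\nabla u\circ X.$$
We write $a\otimes b=ab^T$ and use operator norms for matrices. Then $\det F=1$ and
$$\begin{gathered}X_t=-\nabla\pi\circ X-\rho_0e,\qquad F_t=-HF-e\otimes\nabla\rho_0,\\ g=F^{-T}\nabla\rho_0,\qquad S=-H-e\otimes g,\qquad \operatorname{tr}H=-g_d .\end{gathered}\tag{2}$$

Fix $K\ge1$ and a sequence $c_k\ge1$. For $B\ge2$, call a smooth solution on $[0,T']\subset[0,1]$ **$B$-controlled** if
$$\lambda\le B,\qquad \nabla^2\pi\ge-K,\qquad \sup_t\|X-\mathrm{id}\|_{H^s}\le B,\qquad \|\rho^\circ(0)\|_{H^k}\le c_kB^{k+1}\quad\text{for all }k.$$

**Convention.** $P\lesssim Q$ and $P=O(Q)$ mean $|P|\le B^CQ$, with $C$ independent of $B$, $T'$ and the solution. In this section $C$ depends only on $d$, $K$, $(c_k)$ and the number of derivatives taken.

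We write $a\in\mathcal S$ if $\sup_t\|\partial^\gamma a\|_2\lesssim1$ for every space-time multi-index $\gamma$. The class $\mathcal S_\infty\supset\mathcal S$ is defined in the same way with $L^\infty$. Membership in a class always refers to such uniform bounds.

**Lemma 3.** For a $B$-controlled solution, $X-\mathrm{id}$, $\rho^\circ$ and $\nabla\pi^\circ$ belong to $\mathcal S$. Hence $F,F^{-1},g,H\in\mathcal S_\infty$, and composition with $X$ or $X^{-1}$ preserves $\mathcal S$.

*Proof.* Suppose first that $k\ge s$ and $\|X-\mathrm{id}\|_{H^k}\lesssim1$. Then $G=\rho^\circ\circ X=\rho^\circ(0)+\lambda(X-\mathrm{id})_d$ satisfies $\|G\|_{H^k}\lesssim1$.

Since $F^{-T}=\operatorname{cof}F$, each $(\nabla^j\rho^\circ)\circ X$ with $j\le k$ is a sum of products of one derivative of $G$ and derivatives of $X$. All orders are at most $k$, and at most one exceeds $(k+1)/2$. Put that factor in $L^2$, or the derivative of $G$ if there is none. Sobolev embedding bounds the other factors in $L^\infty$. Thus $\|\rho^\circ\|_{H^k}+\|\nabla\pi^\circ\|_{H^k}\lesssim1$.

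We now prove $\|X-\mathrm{id}\|_{H^k}\lesssim1$ by induction on $k\ge s+1$. Since $k-1-d/2>k/2+1$, the induction hypothesis bounds the derivatives of $X-\mathrm{id}$ and $\nabla\pi^\circ$ of order at most $k/2+1$ in $L^\infty$.

Let $E=\|D^kX\|_2$ and $Z=\partial_y^\gamma X$ with $|\gamma|=k$. By (2),
$$Z_t+HZ=-\partial^\gamma\rho_0\,e-R-\sum_{|\gamma'|=k}G_{\gamma'}\,(\nabla\partial^{\gamma'}\pi^\circ)\circ X .$$
Here each $G_{\gamma'}$ is a polynomial in $F$, and $R$ is a sum of terms
$$(\nabla^l\nabla\pi^\circ\circ X)(D^{k_1}X,\dots,D^{k_l}X),\qquad 2\le l\le k-1,\quad k_i\ge1,\quad \textstyle\sum k_i=k .$$
The numbers $l,k_1,\dots,k_l$ are at most $k-1$, and any two of them sum to at most $k+1$. So $\|R\|_2\lesssim1$.

By the Piola identity and integration by parts,
$$\int G_{\gamma'}Z\cdot(\nabla\partial^{\gamma'}\pi^\circ)\circ X=-\int(\partial^{\gamma'}\pi^\circ\circ X)\Big(G_{\gamma'}\operatorname{tr}(F^{-1}DZ)+F^{-1}Z\cdot\nabla G_{\gamma'}\Big).$$
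The first factor on the right is bounded in $L^2$ by $\|\nabla\pi^\circ\|_{H^{k-1}}\lesssim1$. Applying $\partial^\gamma$ to $\det F=1$ expresses $\operatorname{tr}(F^{-1}DZ)$ as a sum of products of derivatives of $X$. In each product the highest order lies between $2$ and $k$, and the other orders are at most $k/2+1$. So the integral is $O(1+E)$.

Using $H\ge-K$, we get $\frac d{dt}E^2\le2KE^2+O(1+E)$. Since $E(0)=0$, it follows that $E\lesssim1$.

Time derivatives are bounded by differentiating the equation for $\rho^\circ$ and $X_t=u\circ X$. The last assertions follow from the chain rule. ∎

For a vector $\xi\neq0$, let $\Pi_\xi$ be the orthogonal projection onto $\xi^\perp$.

**Lemma 4.** Consider a $B$-controlled solution. Let $\Pi=\mathbb P$, or $\Pi=\Pi_n$ for a constant unit vector $n$. For vector fields $a,b$ that are smooth in time with values in $H^\infty$, there is a unique $z$ of the same regularity with
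$$\Pi F^T(\partial_t+H)z=\Pi a,\qquad(1-\Pi)(F^{-1}z+b)=0,\qquad z(0)=-b(0).$$
It satisfies $\|z\|_{C^1_tL^2}\lesssim\|a\|_{C_tL^2}+\|b\|_{C^1_tL^2}$. If $a,b\in\mathcal S$, then $z\in\mathcal S$.

*Proof.* The field $\psi=F^{-1}z+b$ must lie in $\operatorname{ran}\Pi$ and solve
$$\Pi F^T(\partial_t+H)(F\psi)=\Pi a',\qquad\psi(0)=0,\qquad a'=a+F^T(\partial_t+H)(Fb).$$
The operator $\Pi F^TF$ is coercive on $\operatorname{ran}\Pi$. So this is a linear ODE in a Hilbert space, and it has a unique solution.

Testing with $\psi$ gives
$$\tfrac12\tfrac d{dt}\|F\psi\|_2^2\le K\|F\psi\|_2^2+\|a'\|_2\|\psi\|_2 .$$
Hence $\|\psi\|_{C_tL^2}\lesssim\|a'\|_{C_tL^2}$. Testing with $\psi_t$ then gives the same bound for $\psi_t$.

The projection $\Pi$ commutes with translations. Thus $\partial_y^\gamma\psi$ solves the same problem, with a source involving $\partial_y^\gamma a'$ and lower-order spatial derivatives of $\psi$ and $\psi_t$. Difference quotients justify this, and induction on $|\gamma|$ bounds these derivatives. For higher time derivatives, differentiate in $t$ as well and test with the highest derivative. ∎

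Given a unit vector $n$, define a phase gradient and an amplitude by
$$\xi=F^{-T}n,\qquad\mu_t=(g\cdot\Pi_\xi e)\,\mu,\qquad\mu(0)=1,\qquad A=\mu|\xi|,\qquad p=\xi/|\xi| .$$
By (2), $\xi_t=-S^T\xi=H\xi+\xi_dg$ and $(\log\mu)_t=-\operatorname{tr}H-p_d\,p\cdot g$. Therefore
$$\partial_t\log A=p\cdot Hp-\operatorname{tr}H\le(d-1)K. \tag{3}$$
For a $B$-controlled solution it follows that $\mu\lesssim1$. Lemma 3 also gives $\xi,|\xi|^{-1},\log\mu\in\mathcal S_\infty$.

Write $n_\theta=\sin\theta\,e_1+\cos\theta\,e$. We say that an $e^\ell$-controlled solution on $[0,1]$ **has a layer of strength $h$ at level $\ell$** if, with $\theta=\ell^{-4}$ and $\tau=2/(h\theta^2)$, we have $\tau\le1$ and
$$|g+hn_\theta|+|H-h\cos\theta\,n_\theta\otimes n_\theta|\le h\theta^7\qquad\text{for }|y|\le e^{-\ell},\ 0\le t\le\tau. \tag{4}$$

**Lemma 5.** Suppose there is such a layer, with $\ell$ large depending on $d$ and $K$. Take $n=n_{\theta^3}$. There is $\tau'\le\tau$ such that, for $|y|\le e^{-\ell}$,
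$$p_d\ge\tfrac12\quad\text{on }[0,\tau'],\qquad A\le e^{-\ell^3}\quad\text{on }[\tau',1].$$

*Proof.* In this proof $C$ depends only on $d$. Let $n'=-\cos\theta\,e_1+\sin\theta\,e$ and $\theta'=\theta-\theta^3$. By (2) and (4), $|S-S_*|\le h\theta^7$, where $S_*=h\sin\theta\,n'\otimes n_\theta$.

The equation $\dot\xi_*=-S_*^T\xi_*$ has propagator $\mathrm{Id}-ht\sin\theta\,n_\theta\otimes n'$, whose norm is at most $3/\theta$ for $t\le\tau$. Its solution with $\xi_*(0)=n$ is
$$\xi_*=\sin\theta'\,(n'+x(t)n_\theta),\qquad x(t)=\cot\theta'-ht\sin\theta .$$
Define $\tau'$ by $x(\tau')=1$. Then $\tau'\le\tau$. On $[0,\tau']$ we have $\theta/2\le|\xi_*|\le1$ and $(\xi_*)_d\ge|\xi_*|\cos\theta/\sqrt2$.

Duhamel's formula gives $\sup|\xi-\xi_*|\le6\theta^4\sup|\xi|$ on this interval. Hence $|p-\xi_*/|\xi_*||\le C\theta^3$, and $p_d\ge1/2$. By (3) and (4),
$$\log A(\tau')\le-\int_0^{\tau'}\frac{h\cos\theta}{1+x(t)^2}\,dt+Ch\theta^3\tau\le-\Big(\frac\pi4-\theta'\Big)\cot\theta+C\theta\le-\frac{\ell^4}2 .$$
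For $t\ge\tau'$, (3) gives $\log A\le(d-1)K-\ell^4/2\le-\ell^3$. ∎

## 3. Adding one wave

Fix an even $\varphi\in C_c^\infty((-1,1))$ with $\varphi\ge0$, $\int\varphi=1$ and $\varphi=1$ on $[-\frac14,\frac14]$. For $\delta<1/2$, let $\varphi_\delta$ be the $1$-periodization of $\delta^{-1}\varphi(\omega/\delta)$. Let $f$ be the odd $1$-periodic function with
$$f'=1-\varphi_\delta .$$
It is a smoothed sawtooth with $|f|\le1$.

Let $\chi_0(y)=\exp(-|y|^2/(1-|y|^2))$ for $|y|<1$, extended by zero. For every $M>1$ it satisfies $|\partial^\gamma\chi_0|\le C_{\gamma,M}\chi_0^{1-1/M}$.

Given $M>1$ and a large $\ell$, set
$$B=e^\ell,\qquad\varepsilon=e^{-\ell^2},\qquad\delta=\varepsilon^M,\qquad w=\varepsilon\delta,\qquad\vartheta=\ell^{-12},\qquad n=n_\vartheta,$$
$$\chi(y)=\chi_0(By),\qquad r(y)=\varepsilon^2\chi(y)f(n\cdot y/\varepsilon).$$
The wave $r$ changes by about $\varepsilon^2$ across layers of width $w$. We take the fixed sequence $(c_k)$ large enough, depending only on $d$, $\varphi$ and $\chi_0$, that $\|r\|_{H^k}\le c_kw^{-k}$.

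**Proposition 6.** For each $M>1$ and each integer $J\ge s$ there is $\ell_*(M,J)$, depending also on $d$, $K$ and $(c_k)$, with the following property.

Let $\ell\ge\ell_*$, and let $\bar\rho$ be a $B$-controlled solution on $[0,1]$ with $\nabla^2\bar\pi\ge-K+\varepsilon^{1/2}$. Define $\xi,\mu,A,p$ from $\bar\rho$ and $n$. Assume that
$$\text{at each point of }[0,1]\times\operatorname{supp}\chi,\quad\text{either }p_d\ge\tfrac12\text{ or }A\le e^{-\ell^3}. \tag{5}$$
Then the solution $\rho$ with datum $\bar\rho_0+r$ exists on $[0,1]$, is $e^{\ell^3}$-controlled, and satisfies:

**(i)** $H\ge\bar H-\varepsilon^{1/2}$ at every $(t,y)$.

**(ii)** It has a layer of strength $h=\varepsilon^{1-M}$ at level $\ell^3$, and $h\vartheta^2\ge B$.

**(iii)** Everywhere,
$$|X-\bar X|+|\rho-\bar\rho|+|u-\bar u|\le\varepsilon^{2-1/J},\qquad|\nabla(\rho-\bar\rho)|+|\nabla(u-\bar u)|\le\varepsilon^{1-M-1/J}.$$

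**(iv)** Let $t\in[0,1]$ and $\kappa\in C_b^\infty(\Omega)$. Suppose that for each $y\in\operatorname{supp}\chi$, either $A(t,y)\le e^{-\ell^3}$ or $\kappa(X(t,y))=0$. Then
$$\|\kappa(\rho-\bar\rho)(t)\|_{H^k}\le\varepsilon\|\kappa\|_{C^{2k}}\qquad\text{for }k\le J.$$

**(v)** At $y_*=wn/4$, both $|\rho(0,y_*)-\rho(0,0)|$ and $|u(0,y_*)-u(0,0)|$ are at least $\varepsilon^{2+1/J}$.

## 4. Proof of Proposition 6

We will choose a large integer $L$ and then a large integer $N$, both independent of $\ell$. The exponents implicit in $\lesssim$ may now depend on $M,J,L,N$ as well. Since $\varepsilon=B^{-\ell}$, any fixed positive power of $\varepsilon$ absorbs any fixed power of $B$ when $\ell$ is large. We use this without further comment.

### Step 1. The equations for the displacement

Put $\rho_0=\bar\rho_0+r$. For a map $Y=\bar X+z$, define
$$\mathcal M(z)=\bar F^T(z_t+\bar Hz+re)+(Dz)^T(z_t+re),\qquad\Phi(z)=\int_0^1\operatorname{adj}(\bar F+\varsigma Dz)\,z\,d\varsigma .$$
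With $V=\nabla\bar\pi^\circ\circ\bar X$, we have
$$\begin{aligned}DY^T\big(Y_t+(\rho_0+\lambda Y_d)e\big)&=\mathcal M(z)-\nabla\big(\bar\pi^\circ\circ\bar X+z\cdot V-\tfrac12\lambda z_d^2\big),\\ \det DY-1&=\operatorname{div}\Phi(z).\end{aligned}\tag{6}$$
The first identity follows from $\bar X_t+(\bar\rho_0+\lambda\bar X_d)e=-V$ and $DV=(\bar H-\lambda e\otimes e)\bar F$. The second follows from the Piola identity.

We shall solve
$$\mathcal M(z)+\nabla q=0,\qquad\operatorname{div}\Phi(z)=0,\qquad z(0)=0 \tag{7}$$
to high order. The key algebraic fact is that, for any matrix $Q$,
$$\operatorname{cof}(Q+a\otimes n)\text{ is affine in }a,\qquad\operatorname{cof}(Q+a\otimes n)\,n=\operatorname{cof}(Q)\,n. \tag{8}$$
Both statements are immediate in an orthonormal basis containing $n$.

### Step 2. A formal solution, uniform in $\delta$

A *profile* is a function $G(t,y,\omega)$ that is $1$-periodic in $\omega$. Write $\langle G\rangle$ for its mean in $\omega$, put $\widetilde G=G-\langle G\rangle$, and let $\mathcal IG$ be the mean-zero $\omega$-primitive of $\widetilde G$.

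Let $\varpi=1+\varphi_\delta$, so that $\langle\varpi\rangle=2$. Define two classes of periodic functions of $\omega$, with constants independent of $\delta$:
$$\mathcal F_0:\ \ |\psi'|\le C\varpi,\ \ |\psi^{(l)}|\le C_l\delta^{-l};\qquad\quad\mathcal F_1:\ \ |\psi|\le C\varpi,\ \ |\psi^{(l)}|\le C_l\delta^{-l-1}\qquad(l\ge0).$$
Then $f\in\mathcal F_0$, and $\mathcal F_0$ is an algebra contained in $\mathcal F_1$. Moreover,
$$\mathcal F_0\mathcal F_1\subset\mathcal F_1,\qquad\partial_\omega\mathcal F_0\subset\mathcal F_1,\qquad\mathcal I\mathcal F_1\subset\mathcal F_0,$$
and elements of $\mathcal F_1$ have bounded means. We never multiply two elements of $\mathcal F_1$.

Let $\mathcal S\otimes\mathcal F_i$ denote sums of boundedly many products $a(t,y)\psi(\omega)$ with $a\in\mathcal S$ and $\psi\in\mathcal F_i$.

In (7), replace $r$ by $\varepsilon^2\chi f(\omega)$ and $\nabla$ by $\nabla_y+\varepsilon^{-1}n\partial_\omega$. Treat $\varepsilon$ as a formal variable, with $\delta$ held fixed. We seek formal series $z=\sum_{k\ge2}\varepsilon^kz_k$ and $q=\sum_{k\ge2}\varepsilon^kq_k$.

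The coefficients of $\mathcal M(z)$ and $\Phi(z)$ vanish for $k<2$. For $k\ge2$ they have the form
$$\mathcal M_k=\bar F^T(\partial_t+\bar H)z_k-a_k,\qquad\Phi_k=\bar F^{-1}z_k+b_k,$$
where $a_k$ and $b_k$ depend only on $z_2,\dots,z_{k-1}$. In particular, $a_2=-\chi f\bar F^Te$ and $b_2=0$. System (7) becomes $\widetilde q_2=0$ and, for $k\ge2$,
$$\mathcal M_k+\nabla_yq_k+n\partial_\omega q_{k+1}=0,\qquad n\cdot\partial_\omega\Phi_k+\operatorname{div}_y\Phi_{k-1}=0,\qquad\operatorname{div}_y\langle\Phi_k\rangle=0. \tag{9}$$

**Claim.** There is a solution with $z_k,\widetilde q_k\in\mathcal S\otimes\mathcal F_0$ and $z_k(0)=0$. All its profiles are independent of $\omega$ for $y\notin\operatorname{supp}\chi$.

Suppose that $z_2,\dots,z_{k-1}$ and $\widetilde q_k$ are known. Since $Dz=D_yz+\varepsilon^{-1}\partial_\omega z\otimes n$, the formula for $\mathcal M$ and (8) give
$$a_k,\ b_k\in\mathcal S\otimes\mathcal F_1,\qquad\Pi_na_k,\ n\cdot b_k\in\mathcal S\otimes\mathcal F_0,\qquad b_k(0)=0 .$$

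*The mean part.* Define $\langle z_k\rangle\in\mathcal S$ by Lemma 4, with $\Pi=\mathbb P$ and data $\langle a_k\rangle$, $\langle b_k\rangle$. Then $\operatorname{div}_y\langle\Phi_k\rangle=0$. Also $\langle\mathcal M_k\rangle$ is a gradient, which we call $-\nabla_y\langle q_k\rangle$.

*The oscillating part.* Define $\widetilde z_k$ by Lemma 4, with $\omega$ as a parameter, $\Pi=\Pi_n$, and
$$a=\Pi_n(\widetilde a_k-\nabla_y\widetilde q_k),\qquad b=\big(n\cdot\widetilde b_k+\mathcal I\operatorname{div}_y\Phi_{k-1}\big)n .$$
These data lie in $\mathcal S\otimes\mathcal F_0$ and have mean zero, and $b(0)=0$. By linearity, $\widetilde z_k$ lies in $\mathcal S\otimes\mathcal F_0$, has mean zero and vanishes at $t=0$. For $\Pi=\Pi_n$ the problem is an ODE at each $y$, so $\widetilde z_k$ vanishes outside $\operatorname{supp}\chi$.

Finally, set
$$\widetilde q_{k+1}=-\mathcal I\big(n\cdot(\mathcal M_k+\nabla_yq_k)\big)\in\mathcal S\otimes\mathcal F_0.$$
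All of (9) now holds, which proves the claim.

For later use, the equations for $k=2$ give $\langle z_2\rangle=0$, $\xi\cdot z_2=0$ and
$$\partial_tz_2(0)=-\chi f\,\Pi_ne. \tag{10}$$

### Step 3. The density oscillation is damped at every order

The displacement need not decay in time. We show that the oscillating part of the Eulerian density carries the factor $\mu$ at every order.

In this step $X=\bar X+z$ denotes the formal map. For a formal series $G=\sum_{k\ge0}\varepsilon^kG_k(t,x)$ independent of $\omega$, define $G\circ X$ by Taylor expansion at $\bar X$. Call such a composite *slow*.

There are unique decompositions
$$\bar\rho_0+\varepsilon^2\chi f=\sigma\circ X+\Theta,\qquad X_t=U\circ X+v,\qquad\langle\Theta\rangle=0,\quad\langle v\rangle=0. \tag{11}$$
Indeed, taking means at order $k$ determines $\sigma_k\circ\bar X$ and $U_k\circ\bar X$ recursively. We have $\sigma_0=\bar\rho$, $\sigma_1=0$ and $\sigma_k\in\mathcal S$ for $k\ge2$. The series $\Theta$ and $v$ start at order $\varepsilon^2$, and $\Theta(0)=\varepsilon^2\chi f$.

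Let $\mathcal W$ be the class of functions $a(t,y)$ such that
$$|\partial^\gamma a|\lesssim\mu\chi^{1-1/M}\qquad\text{for every space-time multi-index }\gamma .$$
It contains $\mu\chi$. It is preserved by differentiation, by multiplication by $\mathcal S_\infty$, and by the map $a\mapsto\mu\int_0^t a/\mu$. The last property holds because $\log\mu\in\mathcal S_\infty$.

**Claim.** $\Theta_k,v_k\in\mathcal W\otimes\mathcal F_0$ for all $k$, and $\Theta_2=\mu\chi f$.

We begin with an observation.

$(*)$ *If $W=G\circ X$ is slow and $W_i\in\mathcal W\otimes\mathcal F_1$ for all $i<j$, then $\widetilde W_j\in\mathcal W\otimes\mathcal F_0$.*

To see this, note that $W_i-G_i\circ\bar X$ is a sum of terms $\partial^\gamma G_{i'}\circ\bar X$, with $i'<i$, multiplied by elements of $\mathcal S\otimes\mathcal F_0$. Taking means shows inductively that $G_i\circ\bar X\in\mathcal W$ for $i<j$. Hence $W_j-G_j\circ\bar X\in\mathcal W\otimes\mathcal F_0$, which proves $(*)$.

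The identities (6) also hold formally. So $\det DX=1$, and $DX^T(X_t+\rho_0e)$ is a formal gradient.

Let $\mathbf d=\operatorname{cof}(DX)\nabla$ be the formal Eulerian gradient. Its components commute, and $\mathbf d(G\circ X)=\nabla G\circ X$. By (8),
$$\mathbf d=\varepsilon^{-1}\operatorname{cof}(\bar F+D_yz)\,n\,\partial_\omega+\operatorname{cof}(DX)\nabla_y . \tag{12}$$
The series $\operatorname{cof}(\bar F+D_yz)n$ starts with $\xi$ and has coefficients in $\mathcal S_\infty\otimes\mathcal F_0$. The series $\operatorname{cof}(DX)$ has only nonnegative powers of $\varepsilon$, with coefficients in $\mathcal S_\infty\otimes\mathcal F_1$.

We have $\mathbf d\cdot X_t=0$, $\mathbf d\wedge(X_t+\rho_0e)=0$ and $\partial_t\rho_0=0$. Substituting (11) shows that the following three series are slow:
$$\mathbf d\cdot v,\qquad\mathbf d\wedge(v+\Theta e),\qquad\Theta_t+v\cdot(\nabla\sigma\circ X).$$

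Assume the claim for indices less than $k$. By (12), the coefficients of the first two series lie in $\mathcal W\otimes\mathcal F_1$ up to order $k-2$. Modulo that class, their coefficients of order $k-1$ are $\xi\cdot\partial_\omega v_k$ and $\xi\wedge\partial_\omega(v_k+\Theta_ke)$.

Apply $(*)$ and then $\mathcal I$. This shows that $\xi\cdot v_k$ and $\xi\wedge(v_k+\Theta_ke)$ lie in $\mathcal W\otimes\mathcal F_0$. Therefore
$$v_k+\Theta_k\Pi_\xi e\in\mathcal W\otimes\mathcal F_0 .$$
Applying $(*)$ to the third series at order $k$ gives $\partial_t\Theta_k+v_k\cdot\bar g\in\mathcal W\otimes\mathcal F_0$. Hence
$$\mu\,\partial_t(\Theta_k/\mu)=\partial_t\Theta_k-(\bar g\cdot\Pi_\xi e)\Theta_k\in\mathcal W\otimes\mathcal F_0 .$$
For $k>2$ we have $\Theta_k(0)=0$, so $\Theta_k\in\mathcal W\otimes\mathcal F_0$. For $k=2$ all the remainders above vanish, so $\Theta_2=\mu\chi f$. In both cases the assertion for $v_k$ follows. This proves the claim.

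### Step 4. The gradient and Hessian of the exact solution

Let $z^a$, $\sigma^a$ and $\Theta^a$ be the series truncated after order $N$. Evaluate them at the actual value of $\varepsilon$ and at $\omega=n\cdot y/\varepsilon$. This also makes sense on the torus, because they depend on $\omega$ only in $\operatorname{supp}\chi$. Put $X^a=\bar X+z^a$.

For every unit vector $\mathsf t\perp n$, Step 2 gives
$$|z^a|+|z^a_t|+|\partial_{\mathsf t}z^a|+|\partial_{\mathsf t}z^a_t|\lesssim\varepsilon^2,\qquad|Dz^a|\lesssim\varepsilon/\delta,\qquad\|z^a\|_{C^1_tH^k}\lesssim w^{-k}. \tag{13}$$

From now on, $X,F,g,H$ refer to the exact solution with datum $\rho_0$. Let $\zeta=X^a-X$ and $L\ge d+5$. In this step we work on an interval $[0,T']\subset[0,1]$ on which that solution exists and
$$\|\zeta\|_{C^1([0,T'];H^s)}\le w^L. \tag{14}$$
In particular, $|F|\le1/w$.

*The density.* By (11) and Taylor's theorem, $\rho_0-\sigma^a\circ X^a-\Theta^a$ is $O(\varepsilon^{N+1})$ in $L^2$, and its gradient is $O(\varepsilon^{N+1}/w)$ in $L^\infty$. Take $N\ge(M+1)L$. Then (14) gives
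$$\rho_0=\sigma^a\circ X+\Theta^a+R,\qquad\|R\|_2+\|\nabla R\|_\infty\le w^{L-2}. \tag{15}$$

Apply $F^{-T}\nabla=\operatorname{cof}(F)\nabla$ to (15). The first term gives $\nabla\sigma^a\circ X=\bar g+O(\varepsilon^2)$. The last term gives $O(\varepsilon^2)$. In the middle term we may replace $F$ by $DX^a$ with error $O(\varepsilon^2)$, and then use (12) and Step 3. We obtain
$$g=\bar g+\varepsilon\mu\chi f'\xi+O\big(\varepsilon^2\mu\chi^{1-1/M}\varphi_\delta+\varepsilon^2\big). \tag{16}$$

*The Hessian.* For a unit vector $\mathsf t\perp n$, (2), (13) and (14) give
$$(H-\bar H)F\mathsf t=-(\partial_t+\bar H)(F-\bar F)\mathsf t-(\partial_{\mathsf t}r)e=O(\varepsilon^2).$$
Since $F\mathsf t=\bar F\mathsf t+O(\varepsilon^2)$, we have $|F\mathsf t|^{-1}\lesssim1$. Also, the hyperplane $F(n^\perp)$ has a unit normal $\nu=p+O(\varepsilon^2)$.

The symmetric matrix $H-\bar H$ is thus $O(\varepsilon^2)$ on $\nu^\perp$. Its trace is $-(g-\bar g)_d$. Therefore
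$$H=\bar H-(g-\bar g)_d\;\nu\otimes\nu+O(\varepsilon^2). \tag{17}$$
It is essential that the error here contains no factor $1/\delta$.

By (16),
$$-(g-\bar g)_d\ge\varepsilon\mu\varphi_\delta\big(\chi\xi_d-B^C\varepsilon\chi^{1-1/M}\big)-B^C\varepsilon .$$
The first term on the right vanishes outside $\operatorname{supp}\chi$. Inside it, we use the two cases of (5).

- If $A\le e^{-\ell^3}$, then $\mu\le\delta$, so that term is $O(\varepsilon)$.
- If $p_d\ge1/2$, then $\xi_d^{-1}\lesssim1$. Young's inequality gives
$$B^C\varepsilon\chi^{1-1/M}\le\chi\xi_d+(B^C\varepsilon)^M\xi_d^{1-M}=\chi\xi_d+O(\delta).$$
Since $\delta\varphi_\delta\le C$ and $\mu\lesssim1$, that term is at least $-B^{C'}\varepsilon$.

Together with (17), this proves (i) on $[0,T']$. In particular, $\nabla^2\pi\ge-K$.

By (13), (14) and $\|r\|_{H^k}\le c_kw^{-k}$, the exact solution is therefore $w^{-s-2}$-controlled on $[0,T']$.

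### Step 5. Closing the bootstrap

In this step and the next, $c$ denotes exponents depending only on $d$, $K$, $(c_k)$ and $J$. They are **independent of $L$ and $N$**. Lemmas 3 and 4, applied to the exact solution, give constants of the form $w^{-c}$. Any factor $B^C$ is at most $1/w$ for large $\ell$.

*The residuals.* Let $q^a=\sum_{k\le N}\varepsilon^kq_k+\varepsilon^{N+1}\widetilde q_{N+1}$, and put $a^{\rm res}=\mathcal M(z^a)+\nabla q^a$. By (9), $a^{\rm res}$ is a finite sum of terms of order at least $N+1$, with coefficients in $\mathcal S\otimes\mathcal F_1$. Similarly,
$$\operatorname{div}\Phi(z^a)=\operatorname{div}\Phi^{>N}+\phi,$$
where $\Phi^{>N}$ collects the terms of $\Phi(z^a)$ of order greater than $N$, and
$$\phi=\operatorname{div}\sum_{k\le N}\varepsilon^k\widetilde\Phi_k=\varepsilon^N\operatorname{div}_y\widetilde\Phi_N .$$
The first expression shows that $\phi$ is supported in the unit ball and has integral zero. By the Poincaré inequality and duality, $\|\nabla\Delta^{-1}\phi\|_2\le C\|\phi\|_2$, and the same holds for $\phi_t$.

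Set $b^{\rm res}=\Phi^{>N}+\nabla\Delta^{-1}\phi$. Then $b^{\rm res}(0)=0$, $\operatorname{div}\Phi(z^a)=\operatorname{div}b^{\rm res}$, and
$$\|a^{\rm res}\|_{C_tL^2}+\|b^{\rm res}\|_{C^1_tL^2}\le B^C\varepsilon^N/\delta\le\varepsilon^N/w .$$

*The error equation.* Apply (6) to $Y=X^a$ in two ways. First write $Y=\bar X+z^a$. Then write $Y=X+\zeta$, using the exact solution as background and $r=0$. Comparing the two and applying $\mathbb P$ gives
$$\mathbb PF^T(\partial_t+H)\zeta=\mathbb P\big(a^{\rm res}-(D\zeta)^T\zeta_t\big),\qquad\operatorname{div}\big(F^{-1}\zeta+b(\zeta)-b^{\rm res}\big)=0, \tag{18}$$
where
$$b(\zeta)=\int_0^1\big(\operatorname{adj}(F+\varsigma D\zeta)-\operatorname{adj}F\big)\zeta\,d\varsigma .$$

By Lemma 4 and (14),
$$\|\zeta\|_{C^1_tL^2}\le w^{-c}\big(\varepsilon^N+w^L\|\zeta\|_{C^1_tL^2}\big).$$
For $L$ large the last term is absorbed. Lemma 3 and (13) also give $\|\zeta\|_{C^1_tH^{2s}}\le w^{-c}$. By interpolation,
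$$\|\zeta\|_{C^1_tH^s}\le w^{-c}\varepsilon^{N/2}\le w^{L+1},$$
provided $N\ge2(M+1)(L+1+c)$. This improves (14).

*Starting the bootstrap.* We have $\zeta(0)=0$. System (18) holds without assuming (14), and at $t=0$ it gives
$$\zeta_t(0)=\mathbb Pa^{\rm res}(0)+(1-\mathbb P)\partial_tb^{\rm res}(0).$$
Also, $\zeta_t(0)=z_t^a(0)+\mathbb P(re)$ has $H^{2s}$ norm at most $w^{-c}$. The same interpolation gives $\|\zeta_t(0)\|_{H^s}\le w^{L+1}$.

By continuity, (14) holds throughout the part of $[0,1]$ on which the solution exists. Lemma 3 bounds $\|\rho^\circ\|_{H^s}$ uniformly there. So the solution exists on $[0,1]$, and Step 4 applies on all of it. Since $w^{-s-2}\le e^{\ell^3}$, the solution is $e^{\ell^3}$-controlled.

### Step 6. Proof of (ii)–(v)

**(ii)** Let $h=\varepsilon/\delta$. Clearly $h\vartheta^2\ge B$ for large $\ell$.

For $|y|\le e^{-\ell^3}$ we have $f'=1-1/\delta$ and $\chi=1+O(\varepsilon)$. For $t\le2/(h\vartheta^2)$ we have $\xi=n+O(1/h)$ and $\mu=1+O(1/h)$. So (16) and (17) give
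$$|g+hn|+|H-h\cos\vartheta\,n\otimes n|\lesssim h\,(\varepsilon^{M-1}+\varepsilon).$$
The left side is therefore at most $h\vartheta^7$. Since $\vartheta=(\ell^3)^{-4}$, this is (4) at level $\ell^3$.

**(iii)** By (13) and (14), $|X-\bar X|+|X_t-\bar X_t|\lesssim\varepsilon^2$. The first bound follows from
$$(\rho-\bar\rho)\circ X=r+\bar\rho\circ\bar X-\bar\rho\circ X,\qquad(u-\bar u)\circ X=X_t-\bar X_t+\bar u\circ\bar X-\bar u\circ X .$$
The second follows from (2), since (16) and (17) give $|g|+|H|\lesssim\varepsilon^{1-M}$.

**(iv)** Where $A\le e^{-\ell^3}$, Step 3 gives $|\Theta^a|\lesssim e^{-\ell^3}$. Outside $\operatorname{supp}\chi$, $\Theta^a$ vanishes. So (15) gives
$$\|\kappa(\rho-\sigma^a)(t)\|_2\le w^{L-3}\|\kappa\|_\infty .$$
For $k\le J$, Lemma 3 gives $\|\kappa(\rho-\sigma^a)(t)\|_{H^{2k}}\le w^{-c}\|\kappa\|_{C^{2k}}$. If $L$ is large, interpolation yields
$$\|\kappa(\rho-\sigma^a)(t)\|_{H^k}\le\varepsilon^2\|\kappa\|_{C^{2k}}.$$
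Finally, $\|\sigma^a-\bar\rho\|_{H^J}\lesssim\varepsilon^2$, and (iv) follows.

**(v)** We have $r(0)=0$ and $|r(y_*)|=\frac14\varepsilon^2\chi(y_*)(1-\delta)\ge\varepsilon^2/8$. By (10) and (14),
$$u(0)=\bar u(0)-r\,\Pi_ne+O(\varepsilon^3),\qquad|\Pi_ne|=\sin\vartheta .$$
Between $0$ and $y_*$, the functions $\bar\rho(0)$ and $\bar u(0)$ change by $O(\varepsilon^{M+1})$. Since $M>1$, (v) follows.

This completes the proof of Proposition 6. ∎

## 5. Proofs of the theorems

### The starting solution

*For Theorem 1*, take $\lambda=0$ and
$$\rho^{(0)}(t,x)=-T\bar\rho(T-Tt,x_*+x).$$
Let $K=1+\sup|\nabla^2\pi^{(0)}|$, and enlarge $c_k$ so that $c_k\ge\|\rho^{(0)}(0)\|_{H^k}$. Then $\rho^{(0)}$ is $e^{\ell_0}$-controlled for all large $\ell_0$.

Since $|p_t|\le|S|$, the direction $p$ turns through an angle at most $1$. So $p_d\ge\cos(1+\ell_0^{-12})\ge1/2$, and (5) holds.

Choose $M_0>1$ and $J_0\ge s$ such that
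$$2-\beta_0(M_0+1)-1/J_0>0. \tag{19}$$

*For Theorem 2*, take $K=1$ and the steady solution $\rho^{(0)}=-\lambda x_d$, with $\lambda=\ell_0^{28}$. It is $e^{\ell_0}$-controlled for large $\ell_0$, and $H=\lambda e\otimes e\ge0$.

Here $\xi\equiv n$, so (5) holds. By (3),
$$A(1)=\exp\big(-\lambda\sin^2(\ell_0^{-12})\big)\le e^{-\ell_0^3}. \tag{20}$$
Take $M_0=2$ and $J_0=\max(J,s)$. Note that $\ell_*$ does not depend on $\lambda$.

### The iteration

Fix pairs $(M^i,J^i)$, $i\ge1$, with
$$M^i>1,\qquad J^i\ge J_0,\qquad J^i\to\infty,\qquad \frac2{M^i+1}\to\alpha .$$
Take $\ell_0$ large, in particular at least $\ell_*(M_0,J_0)$ and $\ell_*(M^1,J^1)$. Set $\ell_{j+1}=\ell_j^3$ and $\varepsilon_j=e^{-\ell_j^2}$. We may assume that $\sum_j\varepsilon_j^{1/2}\le1$.

For $j\ge1$, let $(M_j,J_j)=(M^i,J^i)$, where $i\le j$ is the largest index with $\ell_*(M^i,J^i)\le\ell_j$. This index tends to infinity with $j$. So
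$$J_j\to\infty,\qquad\frac2{M_j+1}\to\alpha. \tag{21}$$

Construct $\rho^{(j+1)}$ from $\rho^{(j)}$ by Proposition 6, with parameters $(\ell_j,M_j,J_j)$. The Hessian hypothesis holds at each step by (i).

For $j\ge1$, (ii) says that $\rho^{(j)}$ has a layer at level $\ell_j$. Its parameters satisfy
$$h_j\theta_j^2\ge e^{\ell_{j-1}},\qquad\tau_j=2/(h_j\theta_j^2)\to0 .$$
The new wave has tilt $\ell_j^{-12}=\theta_j^3$ and is supported in $|y|\le e^{-\ell_j}$. So Lemma 5 gives (5), and the iteration continues indefinitely. Lemma 5 also gives $A\le e^{-\ell_j^3}$ on that support for $t\ge\tau_j$.

### The limit

By (iii), the sequences $\rho^{(j)}$, $u^{(j)}$ and $X^{(j)}$ converge uniformly on $[0,1]\times\Omega$. Call the limits $\rho$, $u$ and $X$. By (iv) with $\kappa=1$,
$$\|(\rho^{(j+1)}-\rho^{(j)})(t)\|_{H^{J_j}}\le\varepsilon_j\qquad(j\ge1,\ \tau_j\le t\le1). \tag{22}$$
So $\rho$ is a smooth solution on $(0,1]$.

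**Regularity.** Let $\kappa\in C_b^\infty$ vanish near the origin. The velocities $u^{(j)}$ are uniformly bounded. Hence, for large $j$,
$$\kappa(X^{(j+1)}(t,y))=0\qquad\text{when }|y|\le e^{-\ell_j},\ t\le\tau_j .$$
Then (iv) applies for every $t\in[0,1]$. So $\kappa\rho^\circ$ is bounded in every $H^k$ up to $t=0$.

Interpolating the two bounds in (iii) gives, uniformly in time,
$$\|\rho^{(j+1)}-\rho^{(j)}\|_{C^\beta}+\|u^{(j+1)}-u^{(j)}\|_{C^\beta}\le C\varepsilon_j^{\,2-\beta(M_j+1)-1/J_j}. \tag{23}$$
By (21), this is summable when $\beta<\alpha$.

**The Hölder singularity.** Let $y_j$ be the point in (v) at step $j$, so that $|y_j|=\varepsilon_j^{M_j+1}/4$. The later steps change $\rho$ and $u$ by at most $\sum_{k>j}\varepsilon_k\le\varepsilon_j^3$. Therefore
$$\frac{|\rho(0,y_j)-\rho(0,0)|}{|y_j|^\beta}\ge\tfrac12\,\varepsilon_j^{\,2+1/J_j-\beta(M_j+1)},$$
and the same holds for $u$. By (21), the right side tends to infinity when $\beta>\alpha$.

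**Blowup along a trajectory.** By (i), $H^{(k)}(t,0)\ge H^{(j)}(t,0)-1$ for $k\ge j$. Let $k\to\infty$ and use (4). For $0<t\le\tau_j$ we get
$$H_{11}(t,0)\ge h_j(\cos\theta_j\sin^2\theta_j-\theta_j^7)-1\ge\tfrac12e^{\ell_{j-1}}-1 .$$
So $H_{11}(t,0)\to+\infty$ as $t\downarrow0$. Since $H\ge-K$, also $\operatorname{tr}H(t,0)\to+\infty$. By (2), both $-\partial_1u_1$ and $-\partial_d\rho$ tend to $+\infty$ along $X(t,0)$.

### Conclusion of Theorem 1

The required solution is $-T^{-1}\rho(1-t/T,x-x_*)$. Properties (a)–(c) have just been proved. The last sentence of (b) follows from lower semicontinuity of Hölder seminorms under pointwise convergence.

By (19), (23) for $j=0$, and (22),
$$\|\rho(1)-\rho^{(0)}(1)\|_{C^{\beta_0}}\to0\qquad\text{as }\ell_0\to\infty.$$
This gives the required closeness of the initial data.

For (d), note that the added waves are odd and supported in $|y|\le e^{-\ell_0}$, and that their total size is at most $\sum_j\varepsilon_j^2$. Compact support follows from transport by uniformly bounded velocities. If $\bar\rho\ge0$ and $\bar\rho(T,x_*)>0$, then $\rho^{(j)}(0)\le0$ for all $j$ when $\ell_0$ is large, and transport preserves this sign. In the odd case every $\rho^{(j)}$ is odd by uniqueness, so $X(t,0)=0$. ∎

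### Conclusion of Theorem 2

By (20), conclusion (iv) also applies at step $j=0$, with $t=1$ and $\kappa=1$. Together with (22), this gives
$$\|\rho^\circ(1)\|_{H^J}\le\sum_{j\ge0}\varepsilon_j<\eta$$
for large $\ell_0$. The solution
$$-\lambda^{-1}\rho(1-t/\lambda,x)=x_d-\lambda^{-1}\rho^\circ(1-t/\lambda,x)$$
blows up at $T=\lambda$ and has the stated properties. ∎
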